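\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\e{\mathbf{e}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Optimal Transports from Euclidean Doubling Measures]{On the Regularity of Optimal Transports \\ from Euclidean Doubling Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the optimal transport for quadratic cost is H\"older continuous when the source measure is doubling on Euclidean balls and has nowhere flat support, and the target is, for instance, the uniform measure on a convex body.
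The source may be singular.
Earlier results required doubling on all ellipsoids.
As a consequence, we answer a question from the theory of multivariate quantiles---Is the center-outward median a single point?---affirmatively in every dimension, for distributions with convex support and density locally bounded away from zero and infinity.
An explicit example shows that the hypotheses on source and target cannot be exchanged.
\end{abstract}
\maketitle

\section{Introduction}

Given probability measures $f$ and $g$ on $\R^n$, the optimal transport problem for quadratic cost seeks a map $T$ with $T_\# f = g$ that minimizes $\int |x - T(x)|^2 \, df$.
By the work of Brenier and McCann (\cite{B,M}), when $f$ is absolutely continuous, the minimizer is the gradient of a convex function, $T_{min} = \nabla u$.
The potential $u$ is a weak solution of the Monge--Amp\`ere equation
\[
g(\nabla u) \det D^2 u = f.
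\]

The regularity theory for rough data is due to Caffarelli.
He proved that strictly convex solutions are $C^{1,\sigma}$ when their Monge--Amp\`ere measure is doubling on convex sets (\cite{C1}), and that $T_{min}$ is H\"older continuous up to the boundary when $f$ and $g$ are comparable to Lebesgue measure on convex domains (\cite{C2,C3}).
Jhaveri and Savin (\cite{JS}) then showed that it is enough for the densities $f$ and $g$ to be separately doubling on convex sets, or equivalently on ellipsoids.
Their idea was to replace the Alexandrov maximum principle by a balance of mass, in which doubling is played against a large family of disjoint sets.
Figalli and Jhaveri (\cite{FJ}) extended this to unbounded domains.
Finer boundary estimates, for more regular densities, were recently obtained by Collins and Tong (\cite{CT}) and by Collins, Firester, and Tong (\cite{CFT}).

All of these results need doubling on arbitrarily thin ellipsoids.
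This is much stronger than the usual doubling condition on balls.
For example, the weight $|x|^{-a}$ is doubling on balls for all $a < n$, but, when $n \geq 2$, it is not doubling on ellipsoids once $a \geq 1$.
(For this weight in the plane, see Daskalopoulos and Savin \cite{DS}.)
Under the strong Ma--Trudinger--Wang condition, Loeper (\cite{L}) obtained H\"older continuity from a bound on the mass of balls alone.
But the quadratic cost does not satisfy that condition, and the examples of Wang (\cite{W}) show how badly its solutions can behave for degenerate data.

The gap between the two doubling conditions matters in statistics.
Let $U$ be the spherical uniform distribution, whose density is a multiple of $|x|^{1-n}$ on $B_1$.
The \emph{center-outward quantile function} of a distribution $g$ is the map $Q = \nabla u$, with $u$ convex, that takes $U$ to $g$ (\cite{CGHH,HBCM}).
The \emph{median} of $g$ is the convex set $K = \partial u(0)$.
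For densities locally bounded away from zero and infinity, Figalli (\cite{F}) proved that $Q$ is a homeomorphism away from the origin when the support is $\R^n$.
Del Barrio, Gonz\'alez-Sanz, and Hallin (\cite{BGH}) extended this to convex supports.
These works show that $K$ is a point when $n = 2$.
When $n \geq 3$, they show that $K$ has measure zero, and, to our knowledge, the following question has remained open:
\[
\text{\it Is the median of such a distribution a single point?}
\]

In this paper, we answer this question by removing the ellipsoids from the hypothesis on the source.
We say that $f$ is \emph{doubling on balls} if
\begin{equation}
\label{eqn: balls}
f(B_{2r}(x)) \leq \Lambda f(B_r(x)),
\end{equation}
and that $\spt f$ is \emph{nowhere flat} if, for every unit vector $\e$,
\begin{equation}
\label{eqn: nonflat}
|(z - x) \cdot \e| \geq \kappa r \text{ for some } z \in \spt f \cap B_r(x).
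\end{equation}
Both conditions are required for all $x \in \spt f$ and $0 < r \leq r_1$, with fixed constants $\Lambda \geq 1$, $\kappa \in (0,1)$, and $r_1 > 0$.
Convex bodies are nowhere flat.

Our first result is a global estimate.
(Doubling on convex sets is recalled in Section~\ref{sec: prelim}.)

\begin{theorem}
\label{thm: global}
Let $Y \subset \R^n$ be open, bounded, and convex, and let $g$ be a probability measure with support $\overline{Y}$ that is doubling on convex sets.
Let $f$ be a compactly supported probability measure that is doubling on balls and has nowhere flat support.
Then the optimal plan from $f$ to $g$ is unique, and it is induced by a map $T_{min} \in C^\sigma(\spt f)$.
The exponent $\sigma \in (0,1)$ depends only on $n$, $\Lambda$, $\kappa$, and the doubling constant of $g$.
\end{theorem}

This contains \cite[Theorem~1.1]{JS}.
It applies to the restriction of any Muckenhoupt weight to a ball, to singular doubling measures, and to the natural measures on sets such as the Sierpi\'nski carpet.
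Some condition like \eqref{eqn: nonflat} is needed: if $f$ is uniform on a segment and $g$ is uniform on a disc, there is no transport map that is the gradient of a convex function.

Our second result is the corresponding interior estimate.
When $g \equiv 1$, it says that Caffarelli's $C^{1,\sigma}$ theorem for $\det D^2 u = f$ holds for measures that are only doubling on balls.
Call a density $g$ on an open convex set $Y$ \emph{admissible} if it is bounded away from zero and infinity on each bounded subset of $Y$.
We set $g = 0$ outside of $Y$.

\begin{theorem}
\label{thm: interior}
Let $g$ be admissible on $Y$, and let $u$ be strictly convex on an open convex set $\Omega$, with $\partial u(\Omega) \subset \overline{Y}$.
Suppose that the measure
\[
f(E) := \int_{\partial u(E)} g
\]
satisfies \eqref{eqn: balls} whenever $B_{2r}(x) \subset \Omega$.
Then $u$ is differentiable, and $\nabla u$ is locally H\"older continuous in $\Omega$.
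If $Y = \R^n$ and $g \equiv 1$, the exponent depends only on $n$ and $\Lambda$.
\end{theorem}

Our third result settles the question above.

\begin{theorem}
\label{thm: median}
Let $g$ be an admissible probability density on an open convex set $Y \subset \R^n$.
Then the center-outward median of $g$ is a single point, and $Q$ is a locally H\"older continuous homeomorphism from $B_1$ onto $Y$.
If $Y$ is bounded, then $Q$ is H\"older continuous on $\overline{B}_1$.
\end{theorem}

The same method applies to the Minkowski problem.

\begin{corollary}
\label{cor: minkowski}
A convex body in $\R^{n+1}$ whose surface area measure is doubling on spherical caps is strictly convex.
\end{corollary}

Our final result shows that the asymmetry in Theorem~\ref{thm: global} is real.

\begin{theorem}
\label{thm: example}
For each $n \geq 2$, there are open, bounded convex sets $X, Y \subset \R^n$ and a bounded density $f$, with support $\overline{X}$ and doubling on balls, such that the optimal transport from the uniform measure on $Y$ to $f$ is discontinuous at an interior point of $Y$.
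\end{theorem}

In this example, the potential of the transport from $f$ to the uniform measure is affine on a segment.
So strict convexity and the engulfing property of sections, on which the proofs in \cite{C3,JS} rest, are false in our setting.
What we keep from \cite{JS} is the balance of mass.
We apply it to sections of the dual potential, which lie on the side where doubling on convex sets is available.
The mass sent to the middle of such a section comes from a thin slab.
Many disjoint parallel layers each carry comparable mass, and all of it must be sent somewhere.
This forces a larger section, based at a possibly different point, to have much more volume or noticeably more width.
Volume can jump only so many times, so the width must grow at a geometric rate.

\begin{remark}
The exponents we obtain are not sharp.
In particular, we do not determine the optimal modulus of continuity of $Q$ at the origin.
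\end{remark}

The rest of the paper is arranged as follows.
Section~\ref{sec: prelim} contains the lemmas we need on measures and convex bodies.
The main estimate is proved in Section~\ref{sec: growth}.
From it, we deduce Theorems~\ref{thm: global} and~\ref{thm: interior} in Section~\ref{sec: regularity}, and Theorem~\ref{thm: median} and Corollary~\ref{cor: minkowski} in Section~\ref{sec: applications}.
Section~\ref{sec: example} contains the example.

\section{Preliminaries}
\label{sec: prelim}

The letters $c$ and $C$ stand for positive constants whose values may vary.
A convex body is a compact convex set with nonempty interior.
If $S$ is a bounded convex set with nonempty interior, then $|S|$ is its volume and $\lambda S$ is its dilation by $\lambda$ about its barycenter.

We begin with two definitions.
The first is the doubling condition of \cite{JS}.

\begin{definition}
A measure $g$ is \emph{doubling on convex sets}, with constant $\Lambda_g$, if $g(S) \leq \Lambda_g \, g(\frac12 S)$ for every open, bounded convex set $S$ with barycenter in $\spt g$.
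\end{definition}

A density bounded away from zero and infinity on a convex set $Y$ has this property.
Indeed, dilation by $1/2$ about a point of $\overline{Y}$ maps $Y$ into itself, so $|S \cap Y| \leq 2^n |\frac12 S \cap Y|$.

The second is a weak form of the absolute decay condition of Kleinbock, Lindenstrauss, and Weiss (\cite{KLW}).
It is the only property of the source that we use.

\begin{definition}
A measure $f$ is \emph{decaying} on $Z \subset \spt f$, below the scale $r_0$, if for every $\epsilon > 0$ there is a $\delta = \delta(\epsilon) > 0$ such that
\[
f(\{ z \in B_r(x) : |(z-x) \cdot \e| \leq \delta r \}) \leq \epsilon f(B_{2r}(x))
\]
for all $x \in Z$, $0 < r \leq r_0$, and $|\e| = 1$.
\end{definition}

Condition \eqref{eqn: nonflat} is known as hyperplane diffuseness in Diophantine approximation, where its link with decay is familiar (see \cite{BFKRW}).
We prove the form we need by counting disjoint sets, as in \cite[Lemma~3.2]{JS}.

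\begin{lemma}
\label{lem: decay}
Let $Z \subset \spt f$.
Suppose that \eqref{eqn: balls} and \eqref{eqn: nonflat} hold for $r \leq r_1$ at every point of $\spt f$ within distance $r_1$ of $Z$.
Then $f$ is decaying on $Z$ below the scale $r_1/10$, and $\delta(\epsilon)$ depends only on $\epsilon$, $\Lambda$, and $\kappa$.
\end{lemma}

\begin{proof}
Fix $x \in Z$, $r \leq r_1/10$, and $\e$.
Set $d(z) := |(z - x) \cdot \e|$ and
\[
E := \{ z \in \spt f \cap B_r(x) : d(z) \leq \delta r \}.
\]
Let $\delta r \leq t \leq \kappa r/8$ and $\rho := 4t/\kappa \leq r/2$.
Choose a maximal family of points $z_i \in E$ at mutual distance at least $4\rho$.
The balls $B_{4\rho}(z_i)$ cover $E$, and the balls $B_{2\rho}(z_i)$ are disjoint and contained in $B_{2r}(x)$.

By \eqref{eqn: nonflat}, there are points $w_i \in \spt f \cap B_\rho(z_i)$ with $|(w_i - z_i) \cdot \e| \geq 4t$.
Since $d(z_i) \leq t$,
\[
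B_t(w_i) \subset B_{2\rho}(z_i) \cap \{ t < d \leq 6t/\kappa \}.
\]
Also, $B_{4\rho}(z_i) \subset B_{20t/\kappa}(w_i)$.
So, by \eqref{eqn: balls},
\[
f(E) \leq C(\Lambda,\kappa) \sum_i f(B_t(w_i)) \leq C(\Lambda,\kappa) f(B_{2r}(x) \cap \{ t < d \leq 6t/\kappa \}).
\]
Now take $t = (6/\kappa)^j \delta r$ for $j = 0, 1, \dots$, as long as $t \leq \kappa r/8$.
The corresponding layers are disjoint, and their number $N(\delta)$ tends to infinity as $\delta \to 0$.
Summing gives $N(\delta) f(E) \leq C(\Lambda,\kappa) f(B_{2r}(x))$.
\end{proof}

We end this section with some convex geometry.
If $S$ is a convex body with barycenter $b$, a classical inequality of Minkowski gives
\begin{equation}
\label{eqn: barycenter}
-\tfrac1n (S - b) \subset S - b.
\end{equation}
Let $w(S)$ be the mean width of $S$, that is, twice the average of its support function over the unit sphere.
It is monotone under inclusion, and
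\[
c(n) \diam S \leq w(S) \leq \diam S.
\]

\begin{lemma}
\label{lem: bodies}
Let $S \subset S'$ be convex bodies, $\ell := \diam S$, $A \geq 1$, and $0 < \eta < 1$.
\begin{enumerate}
\item[(i)] If $|S'| \leq A|S|$, then $S' \subset \lambda S$ with $\lambda = C(n) A$.
\item[(ii)] If some point of $S'$ is at distance more than $\eta \ell$ from $S$, then $w(S') \geq (1 + c(n)\eta^n) w(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), John's lemma lets us assume, after an affine map, that $S$ has barycenter $0$ and $B_1 \subset S \subset B_{C(n)}$.
If $z \in S'$, then $S'$ contains the convex hull of $z$ and $B_1$, whose volume is at least $c(n)|z|$.
Hence, $|z| \leq C(n) A$.

For (ii), by convexity, there is a $z \in S'$ at distance exactly $\eta\ell$ from $S$.
Let $\e$ be the unit vector pointing to $z$ from the nearest point of $S$.
Every $y \in S$ satisfies $(z - y) \cdot \e \geq \eta \ell$ and $|z - y| \leq 2\ell$.
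Thus, $(z - y) \cdot \theta \geq \eta\ell/2$ whenever $|\theta - \e| \leq \eta/4$.
So the support function of $S'$ exceeds that of $S$ by $\eta \ell/2$ on a cap of measure at least $c(n)\eta^{n-1}$.
\end{proof}

\section{Sections with a Moving Base Point}
\label{sec: growth}

Throughout this section, $Y$ is open, bounded, and convex, and $g$ is a finite measure with support $\overline{Y}$ that is doubling on convex sets.
We are also given a convex function $u : \R^n \to \R$ with $\partial u(\R^n) \subset \overline{Y}$, and a measure $\pi$, supported in the graph of $\partial u$, whose second marginal is $g$.
The first marginal of $\pi$ is denoted by $f$.

Let $v$ be the Legendre transform of $u$.
It is $+\infty$ outside of $\overline{Y}$.
It is finite in $Y$, since its domain is convex and has full $g$ measure.
Set
\[
D(x,y) := u(x) + v(y) - x \cdot y \geq 0,
\]
so that $D(x,y) = 0$ if and only if $y \in \partial u(x)$.
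Whenever $v(y)$ and $v(y')$ are finite,
\begin{equation}
\label{eqn: identity}
D(x,y) - D(x,y') = D(x',y) - D(x',y') - (x - x') \cdot (y - y').
\end{equation}
We work with the sections of $v$, indexed by their slope $x$:
\[
S_h(x) := \{ y : D(x,y) \leq h \}.
\]
These are compact convex subsets of $\overline{Y}$ that contain $\partial u(x)$.

\begin{lemma}
\label{lem: volume}
For $x_0$ in a bounded set and $0 < h \leq 1$, we have $|S_h(x_0)| \geq c h^n$, where $c$ is independent of $x_0$ and $h$.
\end{lemma}

\begin{proof}
Fix a closed ball $B \subset Y$, and let $M \geq 1$ bound $D(x_0,\cdot)$ on $B$, uniformly in $x_0$.
If $y_0 \in \partial u(x_0)$, then, by convexity, $S_h(x_0)$ contains $y_0 + \frac{h}{M}(B - y_0)$.
\end{proof}

In particular, every section is a convex body.
Given a section $S$, define the closed set
\[
G(S) := \{ x \in \spt f : \partial u(x) \cap \tfrac12 S \neq \emptyset \}.
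\]
Since $\pi$ is supported in the graph of $\partial u$, mass is balanced in the following sense:
\begin{equation}
\label{eqn: balance}
g(\tfrac12 S) \leq f(G(S)), \quad \text{and} \quad f(E) \leq g(F) \text{ if } \partial u(E) \subset F,
\end{equation}
for Borel sets $E$ and $F$.

We first show that $G(S)$ is thin, and that each of its points is the base point of a section containing $S$.
Set
\[
C_1 := 2n + 2 \quad \text{and} \quad C_0 := C_1 + 2.
\]

\begin{lemma}
\label{lem: slab}
Let $S = S_h(x_0)$ and $x_1 \in G(S)$.
Then $S \subset S_{C_1 h}(x_1)$, and
\[
|(x_1 - x_0) \cdot (y - y')| \leq C_1 h \text{ for all } y, y' \in S.
\]
\end{lemma}

\begin{proof}
Choose $y_1 \in \partial u(x_1) \cap \frac12 S$, and let $\psi(y) := (x_1 - x_0) \cdot (y - y_1)$.
By \eqref{eqn: identity}, for $y \in S$,
\begin{equation}
\label{eqn: psi}
0 \leq D(x_1,y) = D(x_0,y) - D(x_0,y_1) - \psi(y) \leq h - \psi(y).
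\end{equation}
So $\psi \leq h$ on $S$.

Let $b$ be the barycenter of $S$, and write $y_1 = b + a/2$ and $y = b + a'$ with $a, a' \in S - b$.
Then
\[
y^* := y_1 - \frac{y - y_1}{2n+1} = b + \frac{n+1}{2n+1}\, a + \frac{n}{2n+1} \Big( -\frac{a'}{n} \Big)
\]
belongs to $S$, by \eqref{eqn: barycenter}.
Hence, $\psi(y) = -(2n+1)\psi(y^*) \geq -(2n+1)h$.
Thus, the oscillation of $\psi$ on $S$ is at most $C_1 h$, and \eqref{eqn: psi} gives $D(x_1,y) \leq C_1 h$.
\end{proof}

The next lemma is the heart of the paper.

\begin{lemma}
\label{lem: growth}
Suppose that $f$ is decaying on $Z$ below the scale $r_0$.
For every $A \geq 1$, there is an $\eta \in (0,1)$, depending only on $A$, $n$, $\Lambda_g$, and $\delta(\cdot)$, with the following property.
Let $S = S_h(x_0)$ and $\ell := \diam S$, and assume that
\[
G(S) \subset Z \quad \text{and} \quad h \leq \eta r_0 \ell.
\]
Then there is an $x_1 \in G(S)$ such that $S' := S_{C_0 h}(x_1)$ contains $S$ and
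\[
\text{either } |S'| \geq A|S| \text{ or } w(S') \geq (1 + c(n)\eta^n) w(S).
\]
\end{lemma}

\begin{proof}
Write $G = G(S)$.
By Lemma~\ref{lem: slab}, $S \subset S_{C_0 h}(x_1)$ for every $x_1 \in G$.
Suppose that both alternatives fail for every $x_1 \in G$.
Then, by Lemma~\ref{lem: bodies},
\begin{equation}
\label{eqn: failure}
S_{C_0 h}(x_1) \subset \lambda S \cap \{ y : \dist(y,S) \leq \eta \ell \} \text{ for all } x_1 \in G,
\end{equation}
where $\lambda = C(n) A$.
Set
\[
r := \frac{h}{\eta \ell} \leq r_0 \quad \text{and} \quad G_r := \bigcup_{x_1 \in G} B_r(x_1).
\]
We compare the masses of $G$ and $G_r$ in two ways.

\medskip
{\bf Step 1: $\partial u(G_r) \subset \lambda S$.}
Let $x_1 \in G$, $|x - x_1| < r$, and $y \in \partial u(x)$.
We may assume that $y \notin S$.
Let $z$ be the point of $S$ nearest to $y$, and set $\e := (y-z)/|y-z|$.
By Lemma~\ref{lem: slab}, $D(x_1,z) \leq C_1 h$.
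Since $D(x,y) = 0 \leq D(x,z)$, \eqref{eqn: identity} gives
\[
D(x_1,y) \leq D(x_1,z) + (x - x_1) \cdot (y - z) \leq C_1 h + r|y - z|.
\]
By the convexity of $D(x_1,\cdot)$,
\begin{equation}
\label{eqn: segment}
D(x_1, z + t\e) \leq C_1 h + rt \text{ for } 0 \leq t \leq |y - z|.
\end{equation}
Note that $\dist(z + t\e, S) = t$.

If $|y - z| > \eta\ell$, take $t = \min\{ |y-z|, 2\eta\ell \}$.
Then $rt \leq 2h$, so $z + t\e \in S_{C_0 h}(x_1)$, while $t > \eta \ell$.
This contradicts \eqref{eqn: failure}.
Therefore, $|y - z| \leq \eta \ell$.
By \eqref{eqn: segment} and \eqref{eqn: failure}, $y \in S_{C_0 h}(x_1) \subset \lambda S$.

\medskip
{\bf Step 2: $G_r$ is not much heavier than $G$.}
The barycenter of $S$ lies in $\spt g$, and $\lambda S$ is contained in the interior of $2\lambda S$.
Let $k := \lceil \log_2 (4\lambda) \rceil$.
By Step 1, \eqref{eqn: balance}, and $k$ applications of the doubling property of $g$,
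\begin{equation}
\label{eqn: upper}
f(G_r) \leq g(\lambda S) \leq \Lambda_g^k \, g(\tfrac12 S) \leq \Lambda_g^k f(G).
\end{equation}

\medskip
{\bf Step 3: $G_r$ is much heavier than $G$.}
Let $\e$ now be the direction of a diameter of $S$.
By Lemma~\ref{lem: slab},
\[
|(x - x_0) \cdot \e| \leq \frac{C_1 h}{\ell} = C_1 \eta r \text{ for all } x \in G.
\]
Choose a maximal family of points $z_i \in G$ at mutual distance at least $r/2$.
The balls $B_{r/2}(z_i)$ cover $G$, and each point of $\R^n$ lies in at most $5^n$ of the balls $B_r(z_i)$.
Moreover, $|(x - z_i) \cdot \e| \leq 4C_1\eta \, (r/2)$ for $x \in G$.
Let
\[
\epsilon := \frac{1}{2 \cdot 5^n \Lambda_g^k} \quad \text{and} \quad \eta := \frac{\min\{ \delta(\epsilon), 1 \}}{4C_1}.
\]
(The integer $k$ does not depend on $\eta$.)
Since $z_i \in Z$ and $r \leq r_0$,
\[
f(G) \leq \sum_i f(G \cap B_{r/2}(z_i)) \leq \epsilon \sum_i f(B_r(z_i)) \leq 5^n \epsilon f(G_r).
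\]

Together with \eqref{eqn: upper}, this yields $f(G) \leq f(G)/2$.
But $f(G)$ is finite, and $f(G) \geq g(\frac12 S) > 0$, because $\frac12 S$ has nonempty interior and lies in $\spt g$.
This is a contradiction.
\end{proof}

Iterating Lemma~\ref{lem: growth} from small heights to larger ones, we obtain a pointwise estimate.

\begin{proposition}
\label{prop: pointwise}
Let $y_0 \in \partial u(x_0)$ and $t_0 > 0$.
Suppose that $f$ is decaying, below the scale $r_0$, on
\[
Z := \{ x \in \spt f : D(x,y_0) \leq t_0 \}.
\]
Then $u$ is differentiable at $x_0$, and
\[
|y - y_0| \leq C|x - x_0|^\sigma \text{ for all } x \in \R^n \text{ and } y \in \partial u(x).
\]
The exponent $\sigma \in (0,1)$ depends only on $n$, $\Lambda_g$, and $\delta(\cdot)$.
The constant $C$ also depends on $r_0$, $t_0$, $Y$, and the constant in Lemma~\ref{lem: volume}.
\end{proposition}

\begin{proof}
We claim that
\begin{equation}
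\label{eqn: diameter}
\diam S_h(x_0) \leq C h^\sigma \text{ for all } h > 0.
\end{equation}
Take $A := C_0^{4n}$, and let $\eta$ be given by Lemma~\ref{lem: growth}.
As all sections lie in $\overline{Y}$, it suffices to consider $h < 1$ so small that
\[
C_1 h^{1/2} \leq t_0 \quad \text{and} \quad h^{1/4} \leq \eta r_0.
\]
We will choose $\sigma \leq 1/4$, so we may also assume that $\diam S_h(x_0) \geq h^{1/4}$.

Let $h_j := C_0^j h$, and let $N$ be the largest integer with $h_N \leq h^{1/2}$.
Starting from $S^0 := S_h(x_0)$, we construct sections
\[
S^0 \subset S^1 \subset \dots \subset S^N \quad \text{with} \quad S^j = S_{h_j}(x_j).
\]
Suppose that $S^j$ has been found and $j < N$.
Since $y_0 \in S^j$, Lemma~\ref{lem: slab} shows that $D(x,y_0) \leq C_1 h_j \leq t_0$ for every $x \in G(S^j)$.
That is, $G(S^j) \subset Z$.
Furthermore,
\[
h_j \leq h^{1/2} \leq \eta r_0 h^{1/4} \leq \eta r_0 \diam S^j.
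\]
So Lemma~\ref{lem: growth} applies, and we let $S^{j+1}$ be the section it provides.

Let $p$ be the number of steps at which the volume is multiplied by at least $A$.
By Lemma~\ref{lem: volume} and the inequality $h^{-1/2} < C_0^{N+1}$,
\[
C_0^{4np} \leq \frac{|Y|}{|S^0|} \leq C h^{-n} \leq C \, C_0^{2n(N+1)}.
\]
Hence, $p \leq N/2 + C$.
At each of the other $N - p$ steps, the mean width is multiplied by at least $1 + c(n)\eta^n$, and it never decreases.
Therefore,
\[
c(n) \diam S^0 \leq w(S^0) \leq (1 + c(n)\eta^n)^{-N/2 + C} \diam Y.
\]
Since $N + 1 > \log(1/h)/(2 \log C_0)$, this proves \eqref{eqn: diameter} with
\[
\sigma := \min \bigg\{ \frac14, \frac{\log(1 + c(n)\eta^n)}{4 \log C_0} \bigg\}.
\]

Letting $h \to 0$ in \eqref{eqn: diameter}, we see that $\partial u(x_0) = \{ y_0 \}$.
Finally, if $y \in \partial u(x)$, then \eqref{eqn: identity} gives
\[
D(x_0,y) \leq (x - x_0) \cdot (y - y_0) \leq |x - x_0| \diam Y.
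\]
So $y$ and $y_0$ both lie in the section of height $|x - x_0| \diam Y$ based at $x_0$, and we conclude by \eqref{eqn: diameter}.
\end{proof}

\section{Global and Interior Regularity}
\label{sec: regularity}

\begin{proof}[Proof of Theorem~\ref{thm: global}]
Let $\pi$ be an optimal plan.
Its support is cyclically monotone.
By Rockafellar's theorem, it lies in the graph of $\partial u$, where $u$ is a convex function given as a supremum of affine functions with slopes in $\overline{Y}$ (see \cite{M}).
In particular, $u$ is finite on $\R^n$ and $\partial u(\R^n) \subset \overline{Y}$.
We are thus in the setting of Section~\ref{sec: growth}.

By Lemma~\ref{lem: decay}, $f$ is decaying on all of $\spt f$.
So Proposition~\ref{prop: pointwise} applies at every $x_0 \in \spt f$, with $t_0 = 1$ and with uniform constants.
Hence, $u$ is differentiable on $\spt f$, the map $T_{min} := \nabla u$ belongs to $C^\sigma(\spt f)$, and $\pi$ is induced by $T_{min}$.
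If $\pi'$ is another optimal plan, then $\int D \, d\pi' = \int D \, d\pi = 0$.
So $\pi'$ is also concentrated on the graph of $T_{min}$, and $\pi' = \pi$.
\end{proof}

The interior estimate is reduced to the same setting by a truncation.

\begin{proof}[Proof of Theorem~\ref{thm: interior}]
Let $B \Subset \Omega$ be an open ball, and choose $R$ so that $\partial u(\overline{B}) \subset B_R$.
Let $\tilde{Y} := Y \cap B_R$, and let $\tilde{g}$ be the restriction of $g$ to $\tilde{Y}$.
Then $\tilde{g}$ is doubling on convex sets, with constant $2^n$ if $g \equiv 1$.
For $y$ in the closure of $\tilde{Y}$, set
\[
\tilde{v}(y) := \max_{x \in \overline{B}} \{ x \cdot y - u(x) \},
\]
and set $\tilde{v} := +\infty$ elsewhere.
Let $\tilde{u}$ be the Legendre transform of $\tilde{v}$.
Since $\partial u(\overline{B})$ lies in the closure of $\tilde{Y}$, we have $\tilde{u} = u$ on $\overline{B}$.

By strict convexity, the maximum defining $\tilde{v}(y)$ is attained at a unique point $\xi(y)$, which depends continuously on $y$.
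Moreover, $y \in \partial \tilde{u}(\xi(y))$.
So $\tilde{u}$ and $\pi := (\xi, \mathrm{id})_\# \tilde{g}$ are as in Section~\ref{sec: growth}, with first marginal $\tilde{f} := \xi_\# \tilde{g}$ supported in $\overline{B}$.
For $x \in B$, we have $\xi(y) = x$ if and only if $y \in \partial u(x)$.
Hence, $\tilde{f} = f$ in $B$.

The image under $\partial u$ of a nonempty open set has nonempty interior, again by strict convexity.
So $B \subset \spt \tilde{f}$, and \eqref{eqn: nonflat} holds with $\kappa = 1/2$ for balls contained in $B$.
By Lemma~\ref{lem: decay}, $\tilde{f}$ is decaying on $\frac34 B$, below some positive scale.

Finally, by strict convexity and compactness, there is a $t_0 > 0$ such that
\[
\{ x \in \overline{B} : u(x) - u(x_0) - y_0 \cdot (x - x_0) \leq t_0 \} \subset \tfrac34 B
\]
for all $x_0 \in \frac12 B$ and $y_0 \in \partial u(x_0)$.
Proposition~\ref{prop: pointwise} now shows that $u \in C^{1,\sigma}(\frac12 B)$.
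\end{proof}

\section{Two Applications}
\label{sec: applications}

\subsection{The Median}

We use the following result, proved in \cite{F} for $Y = \R^n$ and in \cite{BGH} for convex $Y$.
If $g$ is an admissible probability density on $Y$ and $Q = \nabla u$ takes $U$ to $g$, then $u$ is differentiable in $B_1 \setminus \{0\}$, and $Q$ is a homeomorphism from $B_1 \setminus \{0\}$ onto $Y \setminus K$, where $K = \partial u(0)$.

\begin{proof}[Proof of Theorem~\ref{thm: median}]
For $x \in \overline{B}_1$ and $r \leq 2$, the mass $U(B_r(x))$ is comparable to $r^n (r + |x|)^{1-n}$, with constants depending only on $n$.
So $U$ is doubling on balls, and its support is nowhere flat.
If $Y$ is bounded, Theorem~\ref{thm: global} shows that $Q$ is H\"older continuous on $\overline{B}_1$.

Now let $Y$ be arbitrary.
If $u$ were affine on a segment in $B_1$, two distinct nonzero points would have the same image under $Q$.
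Thus, $u$ is strictly convex in $B_1$.
Since $Y$ is convex, $\partial u(B_1) \subset \overline{Y}$.
Since $Q_\# U = g$ and distinct points of $B_1$ have disjoint subdifferentials,
\[
U(E) = \int_{\partial u(E)} g \text{ for all Borel sets } E \subset B_1.
\]
By Theorem~\ref{thm: interior}, $u$ is differentiable in all of $B_1$, and $Q$ is locally H\"older continuous.
In particular, $K = \{ Q(0) \}$.

The map $Q$ is continuous and injective on $B_1$.
By invariance of domain, it is a homeomorphism onto an open subset of $\overline{Y}$, and so of $Y$.
This subset contains both $Y \setminus K$ and $K$, so it equals $Y$.
\end{proof}

\subsection{The Minkowski Problem}

\begin{proof}[Proof of Corollary~\ref{cor: minkowski}]
Let $L \subset \R^{n+1}$ be the body and $m$ its surface area measure.
As $m$ is nonzero and doubling on all caps, it has full support.
Fix a unit vector $\theta_0$.
We must show that the face of $L$ with outer normal $\theta_0$ is a point.

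Let $z_0$ belong to this face.
Choose coordinates so that the origin is interior to $L$ and $z_0$ lies on the positive $x_{n+1}$-axis.
Since $\theta_0 \cdot z_0 > 0$, the vector $\theta_0$ is a positive multiple of $(x_0,1)$ for some $x_0 \in \R^n$.
Set
\[
u(x) := \max_{z \in L} \, (x,1) \cdot z.
\]
Let $Y$ be the interior of the projection of $L$ to $\R^n$, and let $g$ be Lebesgue measure on $Y$.
The upper boundary of $L$ is the graph of $-v$, where $v$ is the Legendre transform of $u$.
We are in the setting of Section~\ref{sec: growth}, with $\pi = (\nabla v, \mathrm{id})_\# g$.

The first marginal $f$ is the image of $\theta_{n+1} m$, restricted to the open upper hemisphere, under the map $\theta \mapsto (\theta_1, \dots, \theta_n)/\theta_{n+1}$.
This map is locally bi-Lipschitz.
So $\spt f = \R^n$, and $f$ is doubling on small balls, uniformly on bounded sets.
By Lemma~\ref{lem: decay}, $f$ is decaying on every bounded set.

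Now $0 \in \partial u(x_0)$, and $\{ x : D(x,0) \leq 1 \}$ is bounded because $0 \in Y$.
By Proposition~\ref{prop: pointwise}, $\partial u(x_0)$ is a point.
As the face projects injectively onto $\partial u(x_0)$, it too is a point.
\end{proof}

\section{Proof of Theorem~\ref{thm: example}}
\label{sec: example}

It suffices to treat $n = 2$, since we can then take products with a cube.
We do not normalize the total masses.
Let $a_\pm := (\pm 1, 0)$, and let $I$ be the segment joining these two points.
Define
\[
r_\pm := |x - a_\pm|, \quad s := r_+ + r_- - 2, \quad \text{and} \quad u := \frac{s^2}{2}.
\]
The function $s$ is convex, nonnegative, and zero exactly on $I$.
So $u$ is convex and $C^1$, and $\nabla u = 0$ exactly on $I$.

\medskip
{\bf Step 1: The density.}
Let $\omega_\pm := (x - a_\pm)/r_\pm$ and $q := 1 + \omega_+ \cdot \omega_-$.
By the law of cosines,
\[
q = \frac{s(s+4)}{2 r_+ r_-}.
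\]
Away from $a_\pm$, we have $\nabla s = \omega_+ + \omega_-$ and $D^2 s = \sum_\pm r_\pm^{-1} \, \omega_\pm^\perp \otimes \omega_\pm^\perp$.
Hence,
\[
\det D^2 s = \frac{q(2-q)}{r_+ r_-} \quad \text{and} \quad (\cof D^2 s) \nabla s \cdot \nabla s = \frac{q^2 (s+2)}{r_+ r_-}.
\]
Since $D^2 u = s D^2 s + \nabla s \otimes \nabla s$, it follows that
\[
f := \det D^2 u = \frac{s^2 q(2-q) + s q^2 (s+2)}{r_+ r_-} = \frac{4q^2(s + q)}{s + 4}.
\]
On bounded sets, $s \leq Cq$, and so $f$ is comparable to $q^3$.

Let $d := \dist(\cdot, I)$ and $\rho := \min\{ r_+, r_- \}$.
We claim that $q$ is comparable to $(d/\rho)^2$.
If $|x_1| \geq 1$, then $d = \rho$ and $1 \leq q \leq 2$.
If $|x_1| < 1$, then $q = 1 - \cos(\alpha_+ + \alpha_-)$, where the angles $\alpha_\pm \in [0,\pi/2]$ satisfy $\sin \alpha_\pm = d/r_\pm$.
The claim follows in both cases.
Therefore, on bounded sets,
\begin{equation}
\label{eqn: density}
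c \, (d/\rho)^6 \leq f \leq C (d/\rho)^6 \leq C.
\end{equation}

\medskip
{\bf Step 2: The domains.}
The Hessian $D^2 u$ is positive definite outside of $I$, and $u$ has superlinear growth.
So $\nabla u$ is a diffeomorphism from $\R^2 \setminus I$ onto $\R^2 \setminus \{0\}$.
Let $X$ be the ellipse $\{ s < R \}$, and let $Y := \nabla u(X)$.
Then $Y$ is the domain enclosed by the curve $\nabla u(\partial X)$, and $0 \in Y$.

As $R \to \infty$, the functions $R^{-2} u(Rx)$ converge smoothly to $2|x|^2$ on $\{ 1/4 \leq |x| \leq 1 \}$.
Hence, $R^{-1} \partial Y$ converges in $C^2$ to a circle.
We fix $R$ so large that $Y$ is convex.

\medskip
{\bf Step 3: Doubling.}
Restrict $f$ to $X$.
For $x \in \overline{X}$ and $r \leq 2$, we claim that
\[
f(B_r(x)) \text{ is comparable to } r^2 \bigg( \frac{d(x) + r}{\rho(x) + r} \bigg)^6.
\]
The upper bound follows from the pointwise bound in \eqref{eqn: density} if $\rho(x) \geq 2r$, and from the boundedness of $f$ otherwise.
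For the lower bound, note that $B_r(x) \cap X$ contains a ball of radius $cr$ on which $d \geq c(d(x) + r)$ and $\rho \leq \rho(x) + r$.
Thus, $f$ is doubling on balls.

\medskip
{\bf Step 4: Conclusion.}
By a change of variables, $\nabla u$ takes $f$ to Lebesgue measure on $Y$.
So the optimal transport in the opposite direction is $\nabla v = (\nabla u)^{-1}$, where $v$ is the Legendre transform of $u$.
This map is continuous on $Y \setminus \{0\}$, and every point of $I$ is a limit of its values as $y \to 0$.
Hence, it has no representative that is continuous at the origin.
\qed

\begin{thebibliography}{99}

\bibitem{BGH} E. del Barrio, A. Gonz\'alez-Sanz, and M. Hallin, \emph{A note on the regularity of optimal-transport-based center-outward distribution and quantile functions}, J. Multivariate Anal. 180 (2020), 104671.

\bibitem{B} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. 44 (1991), 375--417.

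\bibitem{BFKRW} R. Broderick, L. Fishman, D. Kleinbock, A. Reich, and B. Weiss, \emph{The set of badly approximable vectors is strongly $C^1$ incompressible}, Math. Proc. Cambridge Philos. Soc. 153 (2012), 319--339.

\bibitem{C1} L. A. Caffarelli, \emph{Some regularity properties of solutions of Monge Amp\`ere equation}, Comm. Pure Appl. Math. 44 (1991), 965--969.

\bibitem{C2} L. A. Caffarelli, \emph{The regularity of mappings with a convex potential}, J. Amer. Math. Soc. 5 (1992), 99--104.

\bibitem{C3} L. A. Caffarelli, \emph{Boundary regularity of maps with convex potentials}, Comm. Pure Appl. Math. 45 (1992), 1141--1151.

\bibitem{CGHH} V. Chernozhukov, A. Galichon, M. Hallin, and M. Henry, \emph{Monge--Kantorovich depth, quantiles, ranks and signs}, Ann. Statist. 45 (2017), 223--256.

\bibitem{CFT} T. C. Collins, B. Firester, and F. Tong, \emph{Optimal regularity of optimal transport and degenerations of convex cones}, arXiv:2609.37847.

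\bibitem{CT} T. C. Collins and F. Tong, \emph{Boundary regularity of optimal transport maps on convex domains}, Acta Math., to appear; arXiv:2507.05395.

\bibitem{DS} P. Daskalopoulos and O. Savin, \emph{On Monge--Amp\`ere equations with homogeneous right-hand sides}, Comm. Pure Appl. Math. 62 (2009), 639--676.

\bibitem{F} A. Figalli, \emph{On the continuity of center-outward distribution and quantile functions}, Nonlinear Anal. 177 (2018), 413--421.

\bibitem{FJ} A. Figalli and Y. Jhaveri, \emph{Regularity properties of monotone measure-preserving maps}, Adv. Nonlinear Stud. 23 (2023).

\bibitem{HBCM} M. Hallin, E. del Barrio, J. Cuesta-Albertos, and C. Matr\'an, \emph{Distribution and quantile functions, ranks and signs in dimension $d$: a measure transportation approach}, Ann. Statist. 49 (2021), 1139--1165.

\bibitem{JS} Y. Jhaveri and O. Savin, \emph{On the regularity of optimal transports between degenerate densities}, Arch. Ration. Mech. Anal. 245 (2022), 819--861.

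\bibitem{KLW} D. Kleinbock, E. Lindenstrauss, and B. Weiss, \emph{On fractal measures and Diophantine approximation}, Selecta Math. 10 (2004), 479--523.

\bibitem{L} G. Loeper, \emph{On the regularity of solutions of optimal transportation problems}, Acta Math. 202 (2009), 241--283.

\bibitem{M} R. J. McCann, \emph{Existence and uniqueness of monotone measure-preserving maps}, Duke Math. J. 80 (1995), 309--323.

\bibitem{W} X.-J. Wang, \emph{Some counterexamples to the regularity of Monge--Amp\`ere equations}, Proc. Amer. Math. Soc. 123 (1995), 841--845.

\end{thebibliography}

\end{document}
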